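\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\title{\bf Fully nonlinear stochastic PDEs with Lipschitz noise:\\ Failure of It\^o's theorem and sharp wellposedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

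\begin{abstract}
We show that It\^o's existence and uniqueness theorem is false for fully nonlinear uniformly parabolic SPDEs, and we find the condition that replaces it. For every convex, non-affine, uniformly elliptic $F$ with $F(0)<0$ there is a Lipschitz $g$ such that $du=F(u_{xx})dt+g(x,u)dB$, $u(0)=0$, has no solution, not even a local martingale or viscosity solution. For uniformly parabolic Isaacs equations and an adapted noise coefficient $g(t,x,u)$ of class $C^{1,\alpha}$, a global viscosity solution always exists. The comparison principle holds for $\alpha=1$, and for every $\alpha<1$ even classical solutions can be nonunique. For operators $F\in C^{1,\mu}$ the threshold for uniqueness of classical solutions is $\alpha=1/(1+\mu)$. The positive results replace the stochastic characteristics by the solution of a stochastic heat equation.
\end{abstract}

\tableofcontents

\section{Introduction}

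This paper is about the uniformly parabolic It\^o equation
\begin{equation}\label{SPDE}
du=f(t,x,u,Du,D^2u)\,dt+g(t,x,u)\cdot dB_t,\qquad u(0,\cdot)=u_0,
\end{equation}
on the torus $\T^d=(\R/2\pi\mathbb Z)^d$, where $B$ is a finite dimensional Brownian motion and $f$ is nonlinear in $D^2u$. We ask how regular $g$ has to be for \eqref{SPDE} to be wellposed.

For ordinary stochastic equations, It\^o's theorem says that Lipschitz continuity is enough. The same answer holds for semilinear and for monotone parabolic equations; see Pardoux \cite{Pardoux}, Krylov \& Rozovskii \cite{KR}, and Krylov \cite{Krylov}. The familiar counterexamples to uniqueness, such as that of Mueller, Mytnik, \& Perkins \cite{MMP}, use coefficients that are not Lipschitz.

The theory of fully nonlinear SPDEs asks for much more. It was founded by Lions \& Souganidis \cite{LS1,LS3,LS4} and developed by Buckdahn \& Ma \cite{BM}, Diehl \& Friz \cite{DF}, Friz \& Oberhauser \cite{FO}, and many others; Souganidis \cite{Sou} gives a survey. Noise that depends on $(x,u)$ is removed there by a stochastic flow, which is then differentiated several times. For instance, \cite{DF} needs more than four derivatives of $g$ in the Brownian case. Buckdahn, Keller, Ma, \& Zhang \cite{BKMZ}, whose work is our starting point, obtain global wellposedness for convex uniformly parabolic Bellman equations with semilinear noise. They assume that $g$ is a controlled rough path with a large, unspecified number $k_0$ of derivatives, and they point out that approximating $g$ does not help because solutions are not monotone in $g$. The local theory of Agresti \cite{Agresti} requires the noise term to be Lipschitz between Sobolev spaces of high order. As far as we know, it was not known whether the gap between these hypotheses and It\^o's reflects the methods or the equation.

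It reflects the equation. Our results are as follows.

\smallskip
(i) \emph{Lipschitz noise: there may be no solution} (Theorem \ref{T:nonex}). This happens for $du=F(u_{xx})dt+g(x,u)dB$ with $u_0=0$, for \emph{every} convex non-affine uniformly elliptic $F$ with $F(0)<0$ and a suitable $g$.

(ii) \emph{$C^{1,\alpha}$ noise: solutions exist but need not be unique.} Every uniformly parabolic Isaacs equation has a global adapted viscosity solution (Theorem \ref{T:exist}). For each $\alpha<1$ there is a Bellman equation with two classical solutions (Theorem \ref{T:nonuniq}). Its operator is the one in \cite[Example 7.15]{BKMZ}.

(iii) \emph{$C^{1,1}$ noise: the problem is wellposed.} Comparison, uniqueness, and stability hold in every dimension, without convexity, and with no regularity of $g$ in time beyond continuity and adaptedness (Theorem \ref{T:comp} and Corollary \ref{C:stab}).

(iv) \emph{Smooth operators do not remove the effect.} If $f=F(D^2u)$ with $F\in C^{1,\mu}$, classical solutions are unique when $\alpha(1+\mu)>1$ (Theorem \ref{T:classical}) and can be nonunique when $\alpha(1+\mu)<1$. For analytic $F$ the threshold is $g\in C^{1,1/2}$.

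\smallskip
Statements (i)--(iii) are the three regimes of the ODE $\dot y=b(y)$, with $b$ bounded, H\"older, or Lipschitz, shifted by one derivative. The reason is the following. A noise $A\cos(kx)\,dB$ produces a fluctuation of $u$ of size $A/k$, and so a fluctuation of $u_{xx}$ of size $Ak$. A linear operator averages this to zero. A convex one turns it into a mean drift of order $(Ak)^{1+\mu}$. A coefficient $g\in C^{1,\alpha}$ that vanishes at height $u=0$ can oscillate at height $u=y$ with $k=1/y$ and $A=y^{1+\alpha}$. The equation then contains a hidden drift $y^{\alpha(1+\mu)}$, which is not Lipschitz if $\alpha(1+\mu)<1$ and is discontinuous if $\alpha=0$. That a nonlinearity converts fast fluctuations into a drift is familiar from the renormalization of singular SPDEs (Hairer \cite{Hairer}). Here it occurs with a single Brownian motion and coefficients that satisfy It\^o's condition.

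For the positive results we cannot use the flow of $d\Phi=g(t,x,\Phi)\cdot dB$, which is not twice differentiable in general. Its only role, however, is to cancel the martingale part of \eqref{SPDE}, so we may add any drift to it. We add the Laplacian in \emph{both} the position $x$ and the initial height $y$. This gains one derivative. For $g\in C^{1,1}$ the transformed PDE then has log-Lipschitz coefficients, which is just enough for an Osgood argument. The device is related to Zvonkin's transformation \cite{Zvonkin} and to the exponential transform of Hairer \& Labb\'e \cite{HL}. The gradient bound in the comparison proof follows Ishii \& Lions \cite{IL}.

Section \ref{S:prelim} collects estimates for stochastic convolutions, which are proved in the Appendix, and Section \ref{S:setting} fixes the assumptions. Section \ref{S:counter} contains the counterexamples. Classical solutions are treated in Section \ref{S:classical} and viscosity solutions in Sections \ref{S:visc} and \ref{S:comp}. Section \ref{S:concl} summarizes the results and lists what remains open.

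We use three conventions.

1) The horizon $T$ is finite and arbitrary, and stopping times are bounded by $T$.

2) The filtration satisfies the usual conditions and may be larger than that of $B$. Statements about all solutions therefore cover martingale solutions.

3) Constants $C$ and $c$ may change from line to line. In pathwise arguments they may depend on $\omega$.

\section{Preliminary results on stochastic convolutions}\label{S:prelim}

Let $M=\T^d\times\R$, with points $z=(x,y)$, and let $M_j=\T^d\times[j-1,j+1]$ for $j\in\mathbb Z$. Let $P_t=e^{t\Delta}$ be the heat semigroup on $M$. For a progressively measurable field $h$ put
\[
\cS h(t,z)=\int_0^tP_{t-s}h_s(z)\cdot dB_s .
\]
Fields on $\T^d$ are regarded as fields on $M$ that do not depend on $y$. For noninteger $\gamma$, $C^\gamma$ is the usual H\"older space. We write $h\in\cH^\gamma$ if
\[
\sup_j\E\sup_{t\le T}\|h_t\|_{C^\gamma(M_j)}^q<\infty\quad\text{for all }q<\infty .
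\]
By the Borel--Cantelli lemma, such a field satisfies a.s., for each $\eps>0$,
\begin{equation}\label{growth}
\sup_{t\le T}\|h_t\|_{C^\gamma(M_j)}\le C(1+|j|)^\eps\quad\text{for all }j .
\end{equation}

\begin{lem}\label{L:conv}
Let $h\in\cH^\gamma$ with $0\le\gamma<2$, and let $\gamma'<\gamma+1$.

{\rm(i)} $\cS h\in\cH^{\gamma'}$, and $t\mapsto\cS h(t)$ is a.s.\ H\"older continuous in each $C^{\gamma'}(M_j)$.

{\rm(ii)} If $\gamma>1$, then $d\,\cS h=\Delta\cS h\,dt+h\cdot dB$ at each point.

{\rm(iii)} If $h$ is bounded, then $e^{-\cS h}\in\cH^0$.
\end{lem}

At the endpoint we need the precise modulus. Put $\rho(r)=r(1-\log r)$ for $r\le1$ and $\rho(r)=1$ for $r\ge1$. This function is concave and nondecreasing, and $\int_{0+}dr/\rho(r)=\infty$.

\begin{lem}\label{L:loglip}
Let $h\in\cH^{3/2}$ satisfy $\|h_t\|_{C^{1,1}(M_j)}\le K(1+|j|)$ for all $t,j,\omega$. Then a.s., for each $R$,
\[
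|D^2\cS h(t,z)-D^2\cS h(t,z')|\le C\rho(|z-z'|),\qquad t\le T,\ \ |y|,|y'|\le R .
\]
\end{lem}

We also use a special case of Safonov's theorem, as recorded in \cite[Theorem 7.11]{BKMZ}; see also Wang \cite{Wang}.

\begin{thm}\label{T:Saf}
Let $F:\R\to\R$ be convex with $0<\lambda\le F'\le\Lambda$, and let $\psi$ be H\"older continuous on $[0,T]\times\T$. Then $v_t=F(v_{xx}+\psi)-\psi$, $v(0)=0$, has a unique solution $v\in C^{1,2}([0,T]\times\T)$.
\end{thm}

By the maximum principle, the map $\psi\mapsto v$ is nonanticipating and Lipschitz in the uniform norm.

\section{Stochastic PDEs and their solutions}\label{S:setting}

The viscosity theory will be developed under the following assumptions.

\begin{assum}\label{A:g}
The field $g$ is adapted and continuous in $(t,x,y)$. For some $\alpha\in(0,1]$ and all $(t,\omega)$, $\|g(t,\cdot,\cdot)\|_{C^{1,\alpha}(M)}\le L$.
\end{assum}

\begin{assum}\label{A:f}
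There are compact metric spaces $E_1,E_2$ such that, with $e=(e_1,e_2)$,
\[
f(t,x,y,p,X)=\inf_{e_1\in E_1}\sup_{e_2\in E_2}\big[\tr(a^e(t,x)X)+f^e_0(t,x,y,p)\big].
\]
The fields $a$ and $f_0$ are adapted and jointly continuous. The symmetric matrices $a^e$ satisfy $0<\lambda I\le a^e\le\Lambda I$ and are $L$-Lipschitz in $x$. Moreover $|f_0^e(t,x,y,0)|\le L$ and
\[
|f_0^e(t,x,y,p)-f_0^e(t,x',y',p')|\le L\big[(1+|p|)|x-x'|+|y-y'|+|p-p'|\big].
\]
\end{assum}

\begin{assum}\label{A:u0}
The function $u_0$ is deterministic and Lipschitz continuous.
\end{assum}

The next two notions make sense whenever $g$ is Lipschitz.

\begin{defn}
Let $\tau$ be a stopping time and $u$ an adapted continuous field on $[0,\tau]\times\T^d$.

(i) $u$ is a \emph{classical solution} if its paths lie in $C([0,\tau];C^2(\T^d))$ and the integral form of \eqref{SPDE} holds for each $x$.

(ii) $u$ is a \emph{Sobolev solution} if its paths lie in $L^2(0,\tau;H^2(\T^d))$ and the integral form of \eqref{SPDE} holds in $L^2(\T^d)$.
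\end{defn}

\section{Nonexistence and nonuniqueness}\label{S:counter}

In this section $d=1$, $B$ is one dimensional, and $F:\R\to\R$ is convex with $0<\lambda\le F'\le\Lambda$. We write $\av{\psi}$ for the average of $\psi$ over $\T$, and we put
\[
N(r)=F(r)+F(-r)-2F(0),\qquad r\ge0 .
\]
The function $N$ is nonnegative, convex, and nondecreasing. It is unbounded unless $F$ is affine.

\subsection{The additive equation}

Let $h(t,x)$ be deterministic and continuous, with $\av{h(t)}=0$ for all $t$ and $\sup_t\|h(t)\|_{C^{1,\alpha}}<\infty$ for some $\alpha>0$. Consider
\begin{equation}\label{additive}
du=F(u_{xx})\,dt+h(t,x)\,dB_t,\qquad u(0)=0 .
\end{equation}
By Lemma \ref{L:conv} and Theorem \ref{T:Saf}, it has the classical solution $u=Z+v$, where
\begin{equation}\label{Zv}
Z=\cS h,\qquad v_t=F(v_{xx}+Z_{xx})-Z_{xx},\qquad v(0)=0 .
\end{equation}
This solution is adapted to the filtration of $B$. If $h(s,\cdot)$ has period $2\pi/k$ for all $s\le t$, then so do $Z(t,\cdot)$ and, by uniqueness, $v(t,\cdot)$.

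\begin{lem}\label{L:BM}
Almost surely there is $k_*$ such that, for all integers $k\ge k_*$ and all $[s,t]\subset[0,T]$ with $t-s\ge k^{-3/2}$,
\[
\int_s^{t-k^{-2}}|B_{r+k^{-2}}-B_r|\,dr\ge\frac{t-s}{4k}.
\]
\end{lem}

\begin{proof}
For fixed $k$, the variables
\[
Y_j=k^3\int_{2jk^{-2}}^{(2j+1)k^{-2}}|B_{r+k^{-2}}-B_r|\,dr
\]
are nonnegative and i.i.d. Their law does not depend on $k$ and has mean $\sqrt{2/\pi}>3/4$. By Chernoff's bound, a sum of $n$ consecutive ones is below $3n/4$ with probability at most $e^{-cn}$. There are at most $Ck^4$ such sums within $[0,T]$. Hence a.s., for all large $k$, every one of them with $n\ge\sqrt k/3$ is at least $3n/4$. For large $k$ the interval $[s,t]$ contains $n\ge(t-s)k^2/3\ge\sqrt k/3$ consecutive intervals $[2jk^{-2},(2j+2)k^{-2}]$, and the claim follows.
\end{proof}

The next lemma is the rigorous form of the hidden drift. Put $\kappa=1/(16(2+\Lambda))$.

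\begin{lem}\label{L:drift}
Almost surely, the solution of \eqref{additive} satisfies $\av{u(t)}-\av{u(s)}\ge(t-s)F(0)$ for all $s\le t$. If moreover $h=A\cos kx$ on $[s,t]$, with $A>0$, $k\ge k_*$, and $t-s\ge k^{-3/2}$, then
\[
\av{u(t)}-\av{u(s)}\ge(t-s)\big[F(0)+N(\kappa Ak)\big].
\]
\end{lem}

\begin{proof}
Let $m(r)=\av{|u_{xx}(r)|}$. Since $\av{u_{xx}}=0$, both $u_{xx}^+$ and $u_{xx}^-$ have average $m/2$. By Jensen's inequality,
\begin{equation}\label{mean}
\frac{d}{dr}\av{u}=\av{F(u_{xx}^+)}+\av{F(-u_{xx}^-)}-F(0)\ge F(0)+N(m/2).
\end{equation}
This gives the first claim.

For the second, put $q(r)=\av{u(r)\cos kx}$. Integration by parts gives $|q|\le k^{-2}m$, and on $[s,t]$,
\[
dq=\av{(F(u_{xx})-F(0))\cos kx}\,dr+\tfrac A2\,dB .
\]
Therefore, for $s\le r\le t-k^{-2}$,
\[
\tfrac A2|B_{r+k^{-2}}-B_r|\le k^{-2}\big[m(r)+m(r+k^{-2})\big]+\Lambda\int_r^{r+k^{-2}}m .
\]
Integrating in $r$ and using Lemma \ref{L:BM}, we obtain
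\[
\frac{A(t-s)}{8k}\le(2+\Lambda)k^{-2}\int_s^tm .
\]
So the time average of $m/2$ over $[s,t]$ is at least $\kappa Ak$. Now integrate \eqref{mean} and apply Jensen's inequality to $N$.
\end{proof}

\subsection{A Lipschitz equation with no solution}

\begin{thm}\label{T:nonex}
Suppose that $F$ is not affine and $F(0)<0$. There is a bounded Lipschitz function $g:\T\times\R\to\R$ with the following property. If $u_0\ge0$ is continuous and $u$ is a Sobolev solution on $[0,\tau]$ of
\begin{equation}\label{auto}
du=F(u_{xx})\,dt+g(x,u)\,dB_t,\qquad u(0)=u_0,
\end{equation}
then $\tau\le T_0:=\max u_0/|F(0)|$ a.s. In particular, for $u_0=0$ there is no solution on any nontrivial time interval.
\end{thm}

\begin{proof}
\emph{Step 1: the coefficient.} Choose $b>0$ with $N(\kappa b)\ge|F(0)|$, and $\zeta\in C_c^\infty((1/2,4))$ with $\zeta=1$ on $[1,3]$. Put
\[
k_n=8^n,\qquad h_n(x)=b\,k_n^{-1}\cos k_nx,\qquad g(x,y)=\sum_{n\ge1}\zeta(-k_ny)\,h_n(x).
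\]
The terms have disjoint supports and uniformly bounded gradients, so $g$ is Lipschitz. It vanishes for $y\ge0$, and it equals $h_n(x)$ for $-3\le k_ny\le-1$.

\emph{Step 2: barriers.} Let $u^n$ solve \eqref{additive} with $h=h_n$, and write $k=k_n$. We claim that a.s., for all large $n$,
\begin{equation}\label{barrier}
u^n(t,x)-u^n(s,x')\ge-\frac1{8k}\qquad\text{for all }s\le t\le T\text{ and }x,x'\in\T .
\end{equation}
We use the second part of Lemma \ref{L:drift} if $t-s\ge k^{-3/2}$, and the first part otherwise. This gives $\av{u^n(t)}-\av{u^n(s)}\ge-|F(0)|k^{-3/2}$. It is therefore enough to show that $\osc u^n(t,\cdot)\le Ck^{-5/3}$.

In \eqref{Zv} we have $Z=bk^{-1}\xi_t\cos kx$, where
\[
\xi_t=e^{-k^2t}B_t+k^2\int_0^te^{-k^2(t-s)}(B_t-B_s)\,ds .
\]
As $B$ is $1/3$-H\"older, $|\xi_t|\le Ck^{-2/3}$. Hence $|Z|\le Ck^{-5/3}$ and $|Z_{xx}|\le Ck^{1/3}$. Multiplying the equation for $v$ by $v_{xx}$ yields
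\[
\frac12\frac d{dt}\av{v_x^2}\le-\lambda\av{v_{xx}^2}+(\Lambda+1)\|Z_{xx}\|_\infty\av{|v_{xx}|}\le-\frac\lambda2\av{v_{xx}^2}+Ck^{2/3}.
\]
Since $v$ has period $2\pi/k$, we have $\av{v_{xx}^2}\ge k^2\av{v_x^2}$. Thus $\av{v_x^2}\le Ck^{-4/3}$, and
\[
\osc v\le(2\pi/k)\av{|v_x|}\le Ck^{-5/3}.
\]
This proves \eqref{barrier}.

\emph{Step 3: localization.} Let $u$ be a Sobolev solution and put $h_0=0$. Define the random open sets
\[
O_0=\{0<t<\tau,\ u>0\},\qquad O_n=\{0<t<\tau,\ -3<k_nu<-1\},\quad n\ge1 .
\]
We claim that a.s., for all $n\ge0$, the function $w=u-h_nB$ is a viscosity solution of
\begin{equation}\label{plateau}
w_t=F(w_{xx}+h_n''B_t)\quad\text{in }O_n .
\end{equation}
For smooth $\chi$, the martingale part of $\av{\chi w}$ is $\int\av{\chi\,(g(\cdot,u)-h_n)}\,dB$. A continuous local martingale is a.s.\ constant on every interval on which its bracket is constant. So this integral is constant on every interval $I$ with $I\times\operatorname{supp}\chi\subset O_n$. Using countably many $\chi$, we see that \eqref{plateau} holds in the sense of distributions. Hence $w_t$ and $w_{xx}$ are in $L^2_{\rm loc}(O_n)$ and \eqref{plateau} holds a.e. In space dimension $d$, an a.e.\ solution of class $W^{1,2}_{d+1,\rm loc}$ of a uniformly parabolic equation with continuous ingredients is a viscosity solution. This is a consequence of the Krylov--Tso maximum principle; see \cite{CKS}. Since $d=1$, the claim follows.

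\emph{Step 4: $u\ge0$.} Let $\underline u(t)=\min u(t,\cdot)$, and suppose that $\underline u$ takes a negative value before $\tau$. For large $n$, again with $k=k_n$, there are $0<s<t<\tau$ such that
\[
\underline u(s)=-\frac3{2k},\qquad\underline u(t)=-\frac2k,\qquad-\frac2k\le\underline u\le-\frac3{2k}\ \text{ on }[s,t].
\]
By \eqref{barrier}, $\osc u^n(r,\cdot)\le1/(8k)$. So for $r\in[s,t]$ all minimum points of $(u-u^n)(r,\cdot)$ lie in $O_n$.

The function $u^n-h_nB$ is a $C^{1,2}$ solution of \eqref{plateau}, so it can be used as a test function for $w$. It follows that, for $\delta>0$, the function $u-u^n+\delta r$ cannot attain its minimum over $[s,t]\times\T$ at a time $r>s$. Letting $\delta\to0$, we get
\[
\min(u-u^n)(t,\cdot)\ge\min(u-u^n)(s,\cdot).
\]
With \eqref{barrier}, this gives $\underline u(t)\ge\underline u(s)-1/(8k)$, a contradiction.

\emph{Step 5: conclusion.} In $O_0$ the function $u$ solves $u_t=F(u_{xx})$. Testing with functions of $t$ alone gives $u(t,x)\le(\max u_0+F(0)t)^+$. On the event $\{\tau>T_0\}$ we thus have $u=0$ on $[T_0,\tau]\times\T$. Since $g(x,0)=0$, equation \eqref{auto} then reads $0=(\tau-T_0)F(0)$, which is false.
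\end{proof}

\begin{rem}
(i) The proof uses only \eqref{plateau} and the fact that $0$ is not a solution. Both hold, for a.e.\ Brownian path, for viscosity solutions in the sense of \cite[Definition 5.1]{BKMZ}. Indeed, the test functions there are those whose path derivative equals $g(x,\varphi)$. They include $0$ and, near points of $O_n$, the functions $h_nB+\psi$ with $\psi$ smooth. So no periodic viscosity solution exists beyond $T_0$ either, whether adapted or not.

(ii) If $F$ is affine, \eqref{auto} is wellposed for every Lipschitz $g$ \cite{KR}. Among convex uniformly elliptic $F$ with $F(0)<0$, It\^o's theorem therefore holds exactly for the affine ones.
\end{rem}

\subsection{Two classical solutions}

\begin{thm}\label{T:nonuniq}
Suppose that $F(0)=0$ and $N(r)\ge c\,r^{1+\mu}$ for small $r$, where $\mu\in[0,1]$ and $c>0$. Let $\alpha>0$ satisfy $\alpha(1+\mu)<1$. There are a deterministic $g\in C^{1,\alpha}_b([0,\infty)\times\T\times\R)$ with $g(t,x,0)=0$, and a stopping time $\tau>0$ a.s., such that
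\[
du=F(u_{xx})\,dt+g(t,x,u)\,dB_t,\qquad u(0)=0,
\]
has, besides $u\equiv0$, a classical solution that is positive on $(0,\tau]\times\T$. This solution is adapted to the filtration of $B$.
\end{thm}

\begin{proof}
We may take $T\ge1$. Choose an integer $K$ with $K(1-\alpha(1+\mu))>1$, and put $k_n=2^{Kn}$ and $I_n=(2^{-n},2^{1-n}]$. Take $\eta\in C_c^\infty((1,2))$ with $\eta=1$ on $[5/4,7/4]$. Take a smooth $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1/2,\infty)$. Define
\[
h(t,x)=\sum_{n\ge1}\eta(2^nt)\,k_n^{-1-\alpha}\cos k_nx,\qquad
g(t,x,y)=\sum_{n\ge1}\eta(2^nt)\,\chi(k_ny)\,k_n^{-1-\alpha}\cos k_nx .
\]
The derivatives of order $j$ of the $n$th term are bounded by $Ck_n^{j-1-\alpha}$, and the terms have disjoint supports in $t$. Hence $h$ and $g$ are of class $C^{1,\alpha}_b$.

Let $u$ solve the additive equation \eqref{additive}. By Lemma \ref{L:drift}, $\av{u}$ is nondecreasing. We apply the second part of that lemma on the subinterval of $I_{n+1}$ of length $2^{-n-2}$ where $\eta(2^{n+1}t)=1$. Almost surely, for all large $n$ and all $t\in I_n$, we get
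\[
\av{u(t)}\ge2^{-n-2}N(\kappa k_{n+1}^{-\alpha})\ge c\,2^{-n}k_n^{-\alpha(1+\mu)}\ge2/k_n ,
\]
by the choice of $K$. For $t\in I_n$, the function $u(t,\cdot)$ has period $2\pi/k_n$. Hence, for large $n$,
\[
\osc u(t,\cdot)\le(2\pi/k_n)^2\|u_{xx}\|_\infty\le1/k_n .
\]
Thus a.s.\ $u\ge1/k_n$ on $I_n\times\T$ for all large $n$. Consequently
\[
\tau=1\wedge\inf\{t>0:\ t\in I_n\text{ and }\min u(t,\cdot)<1/k_n\text{ for some }n\}
\]
is an a.s.\ positive stopping time. On $(0,\tau]$ we have $u>0$ and $g(t,x,u)=h(t,x)$, so $u$ is the required solution.
\end{proof}

Along both solutions $g_y=0$. They therefore solve the Stratonovich equation as well.

\begin{eg}\label{E:F}
(i) The Bellman operator $F(r)=\frac12(\overline a\,r^+-\underline a\,r^-)$, with $\overline a>\underline a>0$, has $\mu=0$. Uniqueness fails for every $\alpha<1$.

(ii) The analytic operator $F(r)=2r+\sqrt{1+r^2}-1$ has $\mu=1$. Uniqueness fails for every $\alpha<1/2$.

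(iii) For $0<\mu<1$, the operator with $F(0)=0$ and $F'(r)=2+\operatorname{sign}(r)\min(|r|^\mu,1)$ is of class $C^{1,\mu}$. Uniqueness fails for every $\alpha<1/(1+\mu)$.

(iv) Uniqueness fails for $\alpha<1/2$ for \emph{every} $F\in C^2$ with $F(0)=0$, $F'(0)>0$, and $F''(0)\ne0$. Replacing $u$ by $-u$ if necessary, we may assume $F''(0)>0$. We then modify $F$ away from $0$ so that Theorem \ref{T:nonuniq} applies, and stop when $u_{xx}$ reaches the modified region.
\end{eg}

\section{Classical solutions: uniqueness}\label{S:classical}

We now show that the exponent $1/(1+\mu)$ is sharp. In this section $d$ is arbitrary, $g$ satisfies Assumption \ref{A:g}, $u_0\in C^3(\T^d)$, and $f=F(D^2u)$. We assume that $F\in C^{1,\mu}_{\rm loc}$ for some $\mu\in(0,1]$ and that $\lambda I\le DF\le\Lambda I$.

\begin{lem}\label{L:reg}
Every classical solution has paths in $C([0,\tau];C^{2+\beta}(\T^d))$ for all $0<\beta<\alpha$.
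\end{lem}

\begin{proof}
By stopping, we may assume that $\|u(t)\|_{C^2}$ is bounded. Fix $\beta<\beta'<\alpha$ and let $Z=\cS[g(\cdot,u)\mathbf 1_{[0,\tau]}]$. By Lemma \ref{L:conv}, $Z\in C([0,T];C^{2+\beta'})$. The function $v=u-Z$ solves $v_t=F(D^2u)-\Delta Z$.

Write $\delta_\xi\psi=\psi(\cdot+\xi)-\psi$. Then
\[
(\delta_\xi v)_t=\tr(a^\xi D^2\delta_\xi v)+\tr\big((a^\xi-I)D^2\delta_\xi Z\big),\qquad a^\xi=\int_0^1DF(D^2u+s\,\delta_\xi D^2u)\,ds .
\]
For fixed $\omega$, the matrices $a^\xi$ have a modulus of continuity in $(t,x)$ that does not depend on $\xi$. The source term is $O(|\xi|^{\beta'})$, and the initial value is $O(|\xi|)$ in $C^2$. The $W^{1,2}_q$ estimate for continuous coefficients \cite[Chapter IV]{LSU}, with $q$ large, and the Sobolev embedding give
\[
\sup_t\|\delta_\xi v(t)\|_{C^{2-\eps}}\le C|\xi|^{\beta'}\quad\text{for each small }\eps>0 .
\]
Hence $|\delta_\xi\delta_\xi Dv|\le C|\xi|^{1+\beta'-\eps}$, which means that $v$ is bounded in $C^{2+\beta'-\eps}$. Continuity in time with values in $C^{2+\beta}$ follows by interpolation.
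\end{proof}

\begin{thm}\label{T:classical}
If $\alpha(1+\mu)>1$, any two classical solutions agree as long as both are defined.
\end{thm}

\begin{proof}
The argument is an energy estimate of fractional order, as in Krylov's linear theory \cite[Section 5]{Krylov}. The difference $w=u_1-u_2$ solves
\begin{equation}\label{linear}
dw=\tr(aD^2w)\,dt+w\,\sigma\cdot dB,\qquad w(0)=0,
\end{equation}
where $a=\int_0^1DF(D^2u_2+rD^2w)\,dr$ and $\sigma=\int_0^1g_y(t,x,u_2+rw)\,dr$. Choose $\beta<\alpha$ with $\beta(1+\mu)>1$. By Lemma \ref{L:reg} and stopping, we may assume that $\|a\|_{C^{\mu\beta}}$, $\|\sigma\|_{C^\beta}$, and $\|w\|_{C^2}$ are bounded by a deterministic constant.

Fix $s\in(1-\mu\beta,\beta)$ and $\nu\in(1-s,\mu\beta)$. Let $\|\cdot\|_r$ be the norm of $H^r(\T^d)$, and let $(\cdot,\cdot)_s$ be the pairing of $H^{s-1}$ with $H^{s+1}$ that extends the scalar product of $H^s$. Recall that multiplication by a function in $C^\gamma$, $0<\gamma<1$, is bounded on $H^r$ for $|r|<\gamma$. In particular, $\|w\sigma\|_s\le C\|w\|_s$.

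Let $a_\delta$ be the mollification of $a$ at scale $\delta$. Since $|s-1|<\nu$,
\[
\big|(\tr((a-a_\delta)D^2w),w)_s\big|\le C\|a-a_\delta\|_{C^\nu}\|w\|_{s+1}^2\le C\delta^{\mu\beta-\nu}\|w\|_{s+1}^2 .
\]
G\aa rding's inequality for the smooth matrix $a_\delta\ge\lambda I$ gives
\[
(\tr(a_\delta D^2w),w)_s\le-\tfrac\lambda2\|w\|_{s+1}^2+C_\delta\|w\|_s^2 .
\]
Fix $\delta$ small. It\^o's formula for $\|w\|_s^2$ \cite{KR} then yields $\E\|w(t\wedge\tau)\|_s^2\le C\int_0^t\E\|w(r\wedge\tau)\|_s^2\,dr$. Hence $w=0$.
\end{proof}

The counterexample has a consequence for linear equations in nondivergence form. It should be compared with the maximum principle for divergence form equations \cite{KrylovMax}, and with the Schauder theory of Du \& Liu \cite{DL}, where $\sigma\in C^{1+\beta}$.

\begin{cor}
Consider \eqref{linear} with $a$ uniformly elliptic, and with $a,\sigma$ adapted and bounded in $C^\beta(\T^d)$. If $\beta>1/2$, the only classical solution is $0$. For every $\beta<1/2$ there are such coefficients, with $d=1$, for which a classical solution is positive on $(0,\tau]$, where $\tau>0$ a.s.
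\end{cor}

\begin{proof}
The first claim is the preceding energy estimate with $s=1/2$. For the second, take $F$ from Example \ref{E:F}(ii) and $\alpha\in(\beta,1/2)$. Let $u_1$ and $u_2=0$ be the two solutions of Theorem \ref{T:nonuniq}. By Lemma \ref{L:reg}, the coefficients in \eqref{linear} are bounded in $C^\beta$ after stopping.
\end{proof}

\section{Viscosity solutions: definitions and basic properties}\label{S:visc}

From now on Assumptions \ref{A:g}--\ref{A:u0} are in force.

\subsection{The definition}

\begin{defn}
A \emph{chart} is a pair $(\Phi,\Gamma)$ of adapted continuous fields on $[0,T]\times M$ with the following properties. The derivatives of $\Phi$ in $z=(x,y)$ up to order two are jointly continuous, $\Phi_y>0$, and $\Phi(t,x,\cdot)$ maps $\R$ onto $\R$. For each $z$,
\[
\Phi(t,z)=y+\int_0^t\Gamma(s,z)\,ds+\int_0^tg(s,x,\Phi(s,z))\cdot dB_s .
\]
\end{defn}

We write $\Phi^{-1}$ for the inverse in $y$. The substitution $u=\Phi(t,x,v)$ formally turns \eqref{SPDE} into
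\begin{equation}\label{PDE}
v_t=G(t,x,v,Dv,D^2v),\qquad G(t,x,y,p,X)=\inf_{e_1}\sup_{e_2}\big[\tr(a^e(t,x)X)+H^e(t,x,y,p)\big],
\end{equation}
with $v(0)=u_0$, where
\begin{align*}
H^e&=\Phi_y^{-1}\big[\tr(a^eQ)+f_0^e(t,x,\Phi,D_x\Phi+\Phi_yp)-\Gamma\big],\\
Q&=D_x^2\Phi+p\otimes D_x\Phi_y+D_x\Phi_y\otimes p+\Phi_{yy}\,p\otimes p .
\end{align*}
Here $\Phi_y^{-1}$ means $1/\Phi_y$.

\begin{defn}\label{D:visc}
A field $u$ with bounded upper (resp.\ lower) semicontinuous paths is a \emph{viscosity subsolution} (resp.\ \emph{supersolution}) of \eqref{SPDE} if, for some chart, $v=\Phi^{-1}(t,x,u)$ is a.s.\ a viscosity subsolution (resp.\ supersolution) of \eqref{PDE} in $(0,T)\times\T^d$ in the sense of \cite{CIL}. It is a \emph{viscosity solution} if it is continuous, has both properties, and $u(0)=u_0$.
\end{defn}

If $g$ is smooth, the stochastic flow \cite{Kunita} is a chart with $\Gamma=0$. We then recover, in It\^o form, the change of unknown of \cite{LS3,BM} and \cite[Theorem 7.4]{BKMZ}.

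\subsection{Change of chart and consistency}

The following lemma replaces the It\^o--Wentzell formula.

\begin{lem}\label{L:transfer}
Fix a chart and a point $x$. Let $\varphi$ and $b$ be continuous adapted processes with $d\varphi=b\,dt+g(t,x,\varphi)\cdot dB$. Then $\psi_t=\Phi^{-1}(t,x,\varphi_t)$ is a.s.\ of class $C^1$, and
\[
\Phi_y(t,x,\psi_t)\,\dot\psi_t=b_t-\Gamma(t,x,\psi_t).
\]
\end{lem}

\begin{proof}
We drop $x$. By stopping, we may assume that $b$ and $\psi$ are bounded, and that $\Gamma$ and $1/\Phi_y$ are bounded on an interval containing the values of $\psi$.

For $s\le t$ put $D_{s,t}=\varphi_t-\Phi(t,\psi_s)$. Since $\psi_s$ is known at time $s$, it can be substituted into the equation for $\Phi$ on $[s,T]$. This gives
\[
D_{s,t}=\int_s^t[b_r-\Gamma(r,\psi_s)]\,dr+R_{s,t},\qquad R_{s,t}=\int_s^t[g(r,\varphi_r)-g(r,\Phi(r,\psi_s))]\cdot dB_r .
\]
The last integrand is bounded by $L|D_{s,r}|$. Gronwall's lemma gives $\E D_{s,t}^2\le C(t-s)^2$, and then $\E R_{s,t}^2\le C(t-s)^3$.

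By the mean value theorem, $\psi_t-\psi_s=D_{s,t}/\Phi_y(t,\tilde y)$ for some $\tilde y$ between $\psi_s$ and $\psi_t$. Sum this identity over partitions with mesh tending to $0$. The contribution of the terms $R$ tends to $0$ in $L^1$. The remaining sums converge a.s.\ to $\int(b-\Gamma(r,\psi_r))/\Phi_y(r,\psi_r)\,dr$.
\end{proof}

\begin{prop}[Consistency]\label{P:cons}
{\rm(i)} Definition \ref{D:visc} does not depend on the chart.

{\rm(ii)} Let $u$ be adapted with paths in $C([0,T];C^2)$, and let $du=b\,dt+g(t,x,u)\cdot dB$ with $b$ continuous and adapted. Then $u$ is a viscosity subsolution (resp.\ supersolution) if and only if $b\le f(t,x,u,Du,D^2u)$ (resp.\ $\ge$) a.s. The same holds up to a stopping time.
\end{prop}

\begin{proof}
(i) Let $(\tilde\Phi,\tilde\Gamma)$ be a second chart, and put $\Psi(t,x,y)=\Phi^{-1}(t,x,\tilde\Phi(t,x,y))$. Apply Lemma \ref{L:transfer} at countably many points $z$ and use continuity. We find that a.s.\ $\Psi\in C^{1,2}$, $\Psi_y>0$, and $\Phi_y(\cdot,\Psi)\Psi_t=\tilde\Gamma-\Gamma(\cdot,\Psi)$.

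Thus $\tilde\psi\mapsto\psi=\Psi(\cdot,\tilde\psi)$ is an order preserving bijection of $C^{1,2}$ functions. By the chain rule,
\[
\Phi_y\,\big[\psi_t-G(\cdot,\psi,D\psi,D^2\psi)\big]=\tilde\Phi_y\,\big[\tilde\psi_t-\tilde G(\cdot,\tilde\psi,D\tilde\psi,D^2\tilde\psi)\big].
\]
So touching test functions correspond to each other, and so do the viscosity inequalities.

(ii) By Lemma \ref{L:transfer}, $v=\Phi^{-1}(\cdot,u)$ is of class $C^{1,2}$, and $\Phi_y(v_t-G)=b-f$.
\end{proof}

\subsection{The heat chart}

\begin{prop}\label{P:chart}
There is a chart with $\Gamma=\Delta\Phi$, where $\Delta$ acts on both $x$ and $y$. For this chart, a.s.\ there is $C_0$ such that
\begin{equation}\label{H1}
|H^e(t,x,y,p)|\le C_0(1+|y|)(1+|p|^2).
\end{equation}
If $\alpha=1$, then a.s.\ for each $R$ there is $K$ such that, for $|y|,|y'|\le R$,
\begin{equation}\label{H2}
|H^e(t,x,y,p)-H^e(t,x',y',p)|\le K(1+|p|^2)\,\rho(|x-x'|+|y-y'|).
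\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: construction.} As $g$ is bounded and Lipschitz, Picard iteration in the norm $\sup_{t,z}(\E|Z(t,z)|^2)^{1/2}$ yields a unique solution of
\[
Z=\cS h,\qquad h(t,x,y)=g(t,x,y+Z(t,x,y)).
\]
We apply Lemma \ref{L:conv}(i) three times. From $h\in\cH^0$ we get $Z\in\cH^{3/4}$, so $h\in\cH^{3/4}$. Then $Z\in\cH^{3/2}$, so $h\in\cH^{1+\min(\alpha,1/2)}$. Finally $Z\in\cH^{2+\beta}$ for some $\beta>0$.

Put $\Phi=y+Z$. By Lemma \ref{L:conv}(ii), $d\Phi=\Delta\Phi\,dt+g(t,x,\Phi)\cdot dB$. By \eqref{growth}, $\Phi(t,x,\cdot)$ is onto.

\emph{Step 2: monotonicity.} The derivative $\Phi_y$ solves $\Phi_y=1+\cS[\sigma\Phi_y]$, where $\sigma=g_y(\cdot,\Phi)$ is adapted and bounded by $L$. Let $W$ be an independent Brownian motion on $M$ with generator $\Delta$, started at $0$. Then
\[
\Phi_y(t,z)=\E^W\exp\Big(\int_0^t\sigma(s,z+W_{t-s})\cdot dB_s-\frac12\int_0^t|\sigma(s,z+W_{t-s})|^2ds\Big).
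\]
To verify this Feynman--Kac formula, write the stochastic exponential as $1$ plus its stochastic integral and use the Markov property of $W$ at time $t-s$. This shows that the right side solves the same linear equation. It has bounded second moments, and the solution in that class is unique.

Jensen's inequality now gives $\Phi_y\ge\exp(\cS\sigma-L^2t/2)$. By continuity this holds a.s.\ for all $(t,z)$. So $\Phi$ is a chart, and $1/\Phi_y\in\cH^0$ by Lemma \ref{L:conv}(iii). Estimate \eqref{H1} follows from Assumption \ref{A:f} and from \eqref{growth} with $\eps=1/2$, applied to $Z$ and to $1/\Phi_y$.

\emph{Step 3: the endpoint.} If $\alpha=1$, then by \eqref{growth}, a.s.
\[
\|h_t\|_{C^{1,1}(M_j)}\le C\big(1+\|Z_t\|_{C^2(M_j)}\big)^2\le C(1+|j|).
\]
Set $h$ equal to $0$ from the first time at which $\sup_j\|h_t\|_{C^{1,1}(M_j)}/(1+|j|)$ exceeds an integer $n$, and apply Lemma \ref{L:loglip}. For a.e.\ $\omega$ this does not change $h$ once $n$ is large. Hence $D^2\Phi$, and with it $\Gamma$, has modulus $C\rho$ on bounded sets, uniformly in $t$. The functions $\Phi$, $D\Phi$, and $1/\Phi_y$ are locally Lipschitz. This gives \eqref{H2}.
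\end{proof}

\section{Viscosity solutions: comparison principle and existence}\label{S:comp}

\subsection{Comparison}

The next statement is deterministic.

\begin{prop}\label{P:det}
Let $G$ have the form \eqref{PDE}, with $a^e$ as in Assumption \ref{A:f}, and with $H^e$ jointly continuous and $|H^e|\le K(1+|p|^2)$ for $|y|\le R$. Let $v_1$ be a subsolution and $v_2$ a supersolution on $[0,T)\times\T^d$. Assume that $|v_i|\le R$ and $v_1(0)\le u_0\le v_2(0)$, where $u_0$ is $\ell$-Lipschitz.

{\rm(i)} If \eqref{H2} holds, then $v_1\le v_2$.

{\rm(ii)} If $v_1=v_2$, this function is Lipschitz in $x$, with a constant depending only on $K,R,\ell,\lambda,L$, and $d$. This part does not require \eqref{H2}.
\end{prop}

\begin{proof}
\emph{Step 1: the penalization.} We lift all functions to $\R^d$. Write $a^e=\frac\lambda2I+(s^e)^2$ with $s^e$ symmetric and positive. Then $s^e$ is $L_1$-Lipschitz in $x$ in the Hilbert--Schmidt norm, with $L_1=L_1(L,\lambda,d)$. Put
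\[
C_1=\frac{L_1^2+4K}{\lambda},\qquad r_0=\min\Big(1,\frac1{2C_1(1+\ell)}\Big),\qquad\phi(r)=\frac{\log(1+C_1\ell_1r)}{C_1}.
\]
Here $\ell_1\ge2(1+\ell)$ is chosen so large that $\phi(r_0)>2R$. On $[0,r_0]$ we have
\[
1+\ell\le\phi'\le\ell_1,\qquad\phi''=-C_1(\phi')^2 .
\]
For small $\eps>0$ define
\[
\phi_\eps(r)=\begin{cases}r^2/(2\eps),&r\le\ell_1\eps,\\ \ell_1^2\eps/2+\phi(r-\ell_1\eps),&r\ge\ell_1\eps.\end{cases}
\]
Then $\phi_\eps(r)\le r^2/(2\eps)$, $\phi_\eps(r_0)>2R$, and $\ell r\le\phi_\eps(r)+\ell_1^2\eps$ on $[0,r_0]$.

Let $K_1=L_1^2+3K(1+\ell_1^2)$. For $\theta>0$, let $m_\theta$ solve
\[
\dot m=K_1\rho(m)+\theta(T-t)^{-2},\qquad m(0)=\theta .
\]
It is continuous and increasing in $\theta$, and it tends to $\infty$ as $t\to T$. By Osgood's criterion, $m_\theta\to0$ locally uniformly on $[0,T)$ as $\theta\to0$.

\emph{Step 2: the contact point.} Let $\theta^*$ be the infimum of those $\theta>0$ for which
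\begin{equation}\label{double}
v_1(t,x)-v_2(t,x')\le m_\theta(t)+\phi_\eps(|x-x'|)\qquad\text{for }t<T,\ |x-x'|\le r_0 .
\end{equation}
This inequality holds for $\theta\ge2R$. For (i) it suffices to prove that $\theta^*\le\ell_1^2\eps$ and then let $\eps\to0$.

Suppose that $\theta^*>\ell_1^2\eps$, and write $m=m_{\theta^*}$. By semicontinuity and periodicity, \eqref{double} holds for $\theta^*$ with equality at some point $(t,x,x')$. By Step 1, $t>0$ and $r:=|x-x'|<r_0$.

If $r\le\ell_1\eps$, we may replace $\phi_\eps$ by the larger function $r^2/(2\eps)$ without losing the contact. In either case the penalization is then smooth near $x-x'$. Let $p$ and $D$ be its gradient and Hessian there. For $\eta>0$, the theorem on sums \cite[Theorem 8.3]{CIL} provides matrices $X,Y$ with
\begin{equation}\label{sums}
X\xi\cdot\xi-Y\xi'\cdot\xi'\le D(\xi-\xi')\cdot(\xi-\xi')+\eta(|\xi|^2+|\xi'|^2)\qquad\text{for all }\xi,\xi',
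\end{equation}
such that
\begin{equation}\label{ineq}
\dot m\le\sup_e\big[\tr(a^e(t,x)X)-\tr(a^e(t,x')Y)+H^e(t,x,v_1(t,x),p)-H^e(t,x',v_2(t,x'),p)\big].
\end{equation}
We shall apply \eqref{sums} to the columns of $s^e(t,x)$ and $s^e(t,x')$, and then let $\eta\to0$. We omit the terms in $\eta$.

\emph{Case 1: $r>\ell_1\eps$.} Evaluate $\phi'$ and $\phi''$ at $r-\ell_1\eps$. The matrix $D$ has the eigenvalue $\phi''$ in the direction $\mathbf n=(x-x')/r$, and the eigenvalue $\phi'/r$ in the orthogonal directions. Apply \eqref{sums} to $(\mathbf n,-\mathbf n)$, and to the pairs $(\xi,\xi)$ with $\xi$ in an orthonormal basis of $\mathbf n^\perp$. This gives $\tr(X-Y)\le4\phi''$. Since $|p|=\phi'\ge1\ge r$, \eqref{ineq} yields
\[
\dot m\le2\lambda\phi''+L_1^2r\phi'+2K(1+(\phi')^2)\le(L_1^2+4K-2\lambda C_1)(\phi')^2<0 .
\]
This contradicts $\dot m>0$.

\emph{Case 2: $r\le\ell_1\eps$.} Now $D=I/\eps$ and $|p|\le\ell_1$. We may assume that $\ell_1^2\eps\le1$. The trace terms in \eqref{ineq} are at most
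\[
L_1^2r^2/\eps\le L_1^2\ell_1^2\eps\le L_1^2\rho(m).
\]
Equality in \eqref{double} gives $r+|v_1(t,x)-v_2(t,x')|\le3m$. By \eqref{H2} and the concavity of $\rho$, the remaining terms are at most $3K(1+\ell_1^2)\rho(m)$. So $\dot m\le K_1\rho(m)$, which contradicts the equation for $m$. This proves (i).

\emph{Step 3.} For (ii), repeat Step 2 with $\phi$ in place of $\phi_\eps$. A contact with $\theta^*>0$ cannot occur at $x=x'$, and Case 1 excludes all other contacts. So $\theta^*=0$, and $v_1(t,x)-v_1(t,x')\le\phi(|x-x'|)\le\ell_1|x-x'|$ for $|x-x'|\le r_0$.
\end{proof}

\begin{thm}[Comparison]\label{T:comp}
Let Assumptions \ref{A:g}--\ref{A:u0} hold with $\alpha=1$. Let $u_1$ be a viscosity subsolution and $u_2$ a viscosity supersolution of \eqref{SPDE}, with $u_1(0)\le u_0\le u_2(0)$. Then a.s.\ $u_1\le u_2$ on $[0,T)\times\T^d$.
\end{thm}

\begin{proof}
By Proposition \ref{P:cons}(i) we may use the chart of Proposition \ref{P:chart} for both functions. Now apply Proposition \ref{P:det}(i) for each $\omega$.
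\end{proof}

\subsection{Existence and stability}

\begin{thm}[Existence]\label{T:exist}
Let Assumptions \ref{A:g}--\ref{A:u0} hold with any $\alpha\in(0,1]$. Then \eqref{SPDE} has an adapted viscosity solution on $[0,T]$ that is a.s.\ Lipschitz in $x$. It dominates every viscosity subsolution with initial value at most $u_0$. If $\alpha=1$, it is the only viscosity solution.
\end{thm}

\begin{proof}
We use the heat chart and fix $\omega$. The construction of a largest solution by monotone approximation is in the spirit of \cite{CKLS}.

\emph{Step 1: approximation.} Let $R\ge1+(1+\|u_0\|_\infty)e^{C_0T}$. Test with functions of $t$ alone and use \eqref{H1} with $p=0$. This shows that bounded subsolutions starting below $u_0$ are at most $R-1$, and that bounded supersolutions starting above $u_0$ are at least $1-R$.

Let $\pi$ be the projection of $\R$ onto $[-R,R]$. For integers $n\ge C_0$ put
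\[
H_n^e(t,x,y,p)=\sup_{x',y'}\Big[H^e(t,x',\pi(y'),p)-n(1+|p|^2)(|x-x'|+|y-y'|)\Big].
\]
These functions are continuous and satisfy \eqref{H2}, with a constant depending on $n$. They are bounded in absolute value by $C_0(1+|\pi(y)|)(1+|p|^2)$. They decrease locally uniformly to $H^e(t,x,\pi(y),p)$. Let $G_n$ be the corresponding operators.

\emph{Step 2: passage to the limit.} Let $\psi$ be Lipschitz on $\T^d$, with mollification $\psi_\delta$, $0<\delta\le1$. For a constant $C$ depending on $C_0$, $R$, $\Lambda$, $d$, and the Lipschitz constant, but not on $n$, the functions
\begin{equation}\label{bar2}
\psi_\delta\pm C\big(\delta+(t-s)/\delta\big)
\end{equation}
are a supersolution and a subsolution of $v_t=G_n$ for $t\ge s$. At $t=s$ they lie above and below $\psi$.

Use these barriers with $\psi=u_0$. Perron's method \cite{CIL} and Proposition \ref{P:det}(i) give a unique solution $v_n$ of $v_t=G_n$, $v(0)=u_0$. The $v_n$ decrease in $n$ and are bounded by $R-1$. By Proposition \ref{P:det}(ii) they are uniformly Lipschitz in $x$. By \eqref{bar2} with $\psi=v_n(s,\cdot)$, they are uniformly $1/2$-H\"older in $t$. Hence they converge uniformly to a solution $v$ of \eqref{PDE}.

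\emph{Step 3: maximality and adaptedness.} Let $\underline v$ be a bounded subsolution on $[0,t)$ that starts below $u_0$. Then $\max(\underline v,v)$ is a subsolution with values in $[-R,R]$, and so a subsolution for each $G_n$. Thus $\underline v\le v_n$, and $\underline v\le v$ on $[0,t)$.

For fixed $t$ we may carry out the construction on $[0,t]$, with integers $C_0$ and $R$ that are known at time $t$. By uniqueness and stability, each $v_n$ depends continuously on its coefficients, so it is known at time $t$ as well. The limit is the largest subsolution on $[0,t)$, and hence it is the restriction of $v$. So $v$ is adapted.

The field $u=\Phi(\cdot,v)$ has the required properties. Uniqueness for $\alpha=1$ is Theorem \ref{T:comp}.
\end{proof}

In particular, for $\alpha=1$ the solution is the limit of the solutions with mollified noise coefficients.

\begin{cor}[Stability]\label{C:stab}
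Let $g_n$ and $g$ satisfy Assumption \ref{A:g} with $\alpha=1$ and a common $L$, and let $g_n\to g$ uniformly in $(t,x,y,\omega)$. Then the corresponding solutions converge uniformly on $[0,T]\times\T^d$, in probability.
\end{cor}

\begin{proof}
Gronwall's lemma gives $\sup_{t,z}\E|Z_n-Z|^2\to0$ for the heat charts. The moment bounds in the proof of Proposition \ref{P:chart} are uniform in $n$. By interpolation, every subsequence therefore has a further subsequence along which a.s.\ $\Phi_n\to\Phi$ locally uniformly, together with two derivatives.

Fix such an $\omega$, and take $R$ and $\pi$ as in the preceding proof for the limit equation. Replace $y$ by $\pi(y)$ in all the transformed operators. As in Step 2 above, the truncated problems have solutions that are uniformly bounded and equicontinuous. By Proposition \ref{P:det}(i), they converge uniformly to $v$. For large $n$ they thus take values in $(-R,R)$, and so they are the unique solutions of the untruncated problems.
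\end{proof}

\begin{rem}
The operators in Example \ref{E:F}(i)--(iii) satisfy Assumption \ref{A:f}. For them, Proposition \ref{P:cons}(ii) and Step 3 of the proof of Theorem \ref{T:exist} show that the largest solution dominates the positive solution of Theorem \ref{T:nonuniq} on $[0,\tau)$. So there are two distinct global adapted viscosity solutions, and Theorem \ref{T:comp} is false for every $\alpha<1$.
\end{rem}

\section{Concluding remarks}\label{S:concl}

For uniformly parabolic equations \eqref{SPDE}, the role of the regularity of $g$ in $(x,u)$ can be summarized as follows.

\medskip\noindent{\bf A.} $g$ is Lipschitz. There may be no solution, even locally and even for autonomous equations with an analytic convex operator.

\medskip\noindent{\bf B.} $g\in C^{1,\alpha}$ with $\alpha<1$. A global adapted viscosity solution exists. Uniqueness can fail, also among classical solutions.

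\medskip\noindent{\bf C.} $g\in C^{1,1}$. Existence, comparison, and stability hold for Isaacs equations.

\medskip\noindent{\bf D.} $f=F(D^2u)$ with $F\in C^{1,\mu}$. Classical solutions are unique for $\alpha>1/(1+\mu)$ and can be nonunique for $\alpha<1/(1+\mu)$.

\medskip
The negative results apply to any larger class of equations. In particular, no general theory of the equations in \cite{BKMZ} can give uniqueness for all $g\in C^{1,\alpha}$ with $\alpha<1$. The positive results are more limited. They use uniform ellipticity, and they do not cover noise that depends on $Du$. Whether $C^{1,1}$ is enough in those two situations is left open, as is the critical case $\alpha=1/(1+\mu)$ for $\mu>0$. The coefficient in Theorem \ref{T:nonuniq} depends on time, unlike the one in Theorem \ref{T:nonex}. Both examples rely on joint dependence on $x$ and $u$. We do not know whether It\^o's theorem survives for Lipschitz $g=g(u)$.

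\section{Appendix: Proofs for the results in Section \ref{S:prelim}}

\begin{proof}[Proof of Lemma \ref{L:conv}]
Choose a noninteger $\gamma''$ with $\max(\gamma,\gamma')<\gamma''<\gamma+1$, and $\eta\in(0,1/2)$ with $\gamma''-\gamma+2\eta<1$. Put $[h]_j=\sum_ie^{-|i-j|}\|h\|_{C^\gamma(M_i)}$. The Gaussian bounds for the heat kernel give, for $t,\delta\le T$,
\begin{align*}
\|P_th\|_{C^{\gamma''}(M_j)}&\le Ct^{-(\gamma''-\gamma)/2}[h]_j,\\
\|(P_{t+\delta}-P_t)h\|_{C^{\gamma''}(M_j)}&\le C\delta^\eta t^{-(\gamma''-\gamma)/2-\eta}[h]_j .
\end{align*}
Both powers of $t$ are square integrable at $0$. Apply the Burkholder--Davis--Gundy inequality to the derivatives of $\cS h(t)-\cS h(t')$ and to their spatial differences. Use the embedding $W^{s,q}\subset C^{\gamma'}$ for a noninteger $s\in(\gamma',\gamma'')$ and large $q$. This gives
\[
\E\|\cS h(t)-\cS h(t')\|_{C^{\gamma'}(M_j)}^q\le C|t-t'|^{\eta q},
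\]
uniformly in $j$. Kolmogorov's criterion yields (i).

If $\gamma>1$, then $\Delta P_th=O(t^{(\gamma-2)/2})$ is square integrable at $0$. So (ii) follows from the stochastic Fubini theorem.

For (iii), put $\zeta=\cS h$. Each $\zeta(t,z)$ is the terminal value of a martingale with bracket at most $T\|h\|_\infty^2$. Hence all moments of $e^{-\zeta(t,z)}$ are bounded uniformly in $(t,z)$. Combine this with the inequality $|e^{-\zeta}-e^{-\zeta'}|\le(e^{-\zeta}+e^{-\zeta'})|\zeta-\zeta'|$ and the increment bounds from (i). Kolmogorov's criterion then gives $e^{-\zeta}\in\cH^0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:loglip}]
By Lemma \ref{L:conv}, the field $Y=D^2\cS h$ is continuous. For $|y|\le R+1$ and $t\le T$ we have the deterministic bounds
\[
|D^2P_th_s|\le C,\qquad|D^3P_th_s|\le Ct^{-1/2},\qquad|\partial_tD^2P_th_s|\le Ct^{-1}.
\]
Let $|z-z'|\le r\le1/2$ and $|t-t'|\le r^2$. Each entry of $Y(t,z)-Y(t',z')$ is the terminal value of a martingale whose bracket is at most
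\[
Cr^2+C\int_0^T\min(1,r^2/s)\,ds+C\int_0^T\min(1,r^2/s)^2ds\le Cr^2\log(1/r).
\]
Consider the grid in $[0,T]\times\T^d\times[-R-1,R+1]$ with time step of order $4^{-n}$ and space step of order $2^{-n}$. By the exponential martingale inequality, the increment of $Y$ between two neighbors exceeds $b\,n2^{-n}$ with probability at most $Ce^{-cb^2n}$. There are at most $C2^{(d+3)n}$ pairs of neighbors. For large $b$, the Borel--Cantelli lemma shows that a.s.\ all these increments are at most $Cn2^{-n}$, for all $n$.

If $|z-z'|\le2^{-n}$, the points $(t,z)$ and $(t,z')$ are joined by a chain with a bounded number of steps from each grid of level at least $n$. Therefore
\[
|Y(t,z)-Y(t,z')|\le C\sum_{i\ge n}i2^{-i}\le Cn2^{-n},
\]
which is the claim.
\end{proof}

\end{document}
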